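\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,float,algorithm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\Ot}{\widetilde{O}}

\title{Fast determinant computation on planar graphs\\ with operator adapted wavelets and hierarchical correction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized method that computes the log-determinant of a symmetric diagonally dominant M-matrix with a planar graph, together with the diagonal and edge entries of its inverse. For order $n$, condition number $\kappa$ and accuracy $\ve$, it uses $n\log^{O(1)}(n\kappa/\ve)$ operations. In particular, the number of spanning trees of a weighted planar graph and the effective resistances of all its edges can be computed to high precision in nearly linear time, where nested dissection needs $O(n^{\omega/2})$ operations. First, operator adapted wavelets attached to nested separators block-diagonalize the matrix. Next, each block is processed by a correction iteration that combines a crude sparse approximation with an accurate compressed one. The compression rests on a determinantal inequality: of the two off-diagonal blocks of a totally nonnegative matrix, at least one has exponentially decaying singular values. Degrees and geometry are unrestricted, and the weights enter only through $\log\kappa$.
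\end{abstract}

\section{Introduction}

Linear systems in graph Laplacians can be solved to high accuracy in nearly linear time \cite{ST14}. Much less is known for the determinant, and for the entries of the inverse on the diagonal and on the edges. The determinant counts spanning trees and normalizes Gaussian Markov random fields. The entries give marginal variances and effective resistances. On general graphs, computing such quantities to high accuracy is at least as hard as detecting triangles \cite{MNSUW}. It is natural to ask whether nearly linear time is possible on planar graphs.

Nested dissection \cite{LRT} remains the standard tool for this class. It takes $O(n^{3/2})$ operations, or $O(n^{\omega/2})$ if $k\times k$ matrices are multiplied in $O(k^\omega)$ operations (see also \cite{AY}). Present bounds on $\omega$ give about $n^{1.19}$, and we know of no better bound at accuracy $\ve=n^{-10}$, say. Sampling methods apply to all graphs but pay a power of $1/\ve$. Up to logarithms, effective resistances in a sparse graph cost $n\ve^{-2}$ \cite{SS}, and the spanning tree count costs $n^{3/2}\ve^{-1}$ \cite{LPY}, following \cite{DPPR,CGPSSW}. The approximate nested dissection of \cite{GHP,DGGLPSY} also depends polynomially on $1/\ve$.

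For discretized elliptic equations, one can compress the dense matrices that arise in elimination \cite{BH,XCGL}. Sparse factorizations then yield log-determinants and entries of the inverse in nearly linear time \cite{SSO,SO}. The guarantees require a regular geometry and coefficients of bounded contrast. Even the recent sharp local approximation rates \cite{HMP} have the contrast in the exponent. These results therefore do not cover arbitrary planar graphs, weighted or not.

Xie, Zhang and Owhadi \cite{XZO} compute low eigenpairs by combining two devices. Operator adapted wavelets, or gamblets \cite{Ow}, block-diagonalize the operator. On each level a raw approximation is then corrected by fast linear solves, so that dense factorizations are needed only in small subspaces. Their analysis uses the uniform conditioning and the exponential decay of gamblets. Neither is available for a general planar graph.

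The purpose of this paper is to answer the question above, by a form of nested dissection that resembles that scheme in pairing block-diagonalization with iterative correction. Theorem \ref{thm:main} gives the bound $n\log^{O(1)}(n\kappa/\ve)$ for every symmetric diagonally dominant M-matrix with a planar graph. Spectral sparsification takes the place of uniform conditioning. Total nonnegativity takes the place of exponential decay: we prove that it forces a hierarchical low rank structure, adapted to the matrix, with logarithmic ranks (Lemma \ref{lem:tn} and Theorem \ref{thm:stair}). A separator with $k$ vertices can then be eliminated in nearly $k^2$ operations.

Several ingredients come from earlier work. Total nonnegativity of planar response matrices is due to \cite{CIM,Fo}, and its periodic version on a cylinder is studied in \cite{LP}. Our use of it is modeled on the use of the Monge property for planar shortest paths by Fakcharoenphol and Rao \cite{FR}; see \cite{MW} for pieces with several holes. Exponential decay of singular values is known for special classes such as Cauchy and positive definite Hankel matrices \cite{BT}. To our knowledge, the low rank structure of general totally nonnegative matrices and the resulting complexity bound are new.

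\paragraph{Outline} Section \ref{sec:gamblet} constructs the gamblet decomposition of a planar graph and proves that its blocks can be compressed. Section \ref{sec:method} presents the correction step, the multilevel method and their analysis.

\paragraph{Notation} We write $M[X,Y]$ for a submatrix, $\|\cdot\|$ for the Euclidean and spectral norms, and $\sigma_1\ge\sigma_2\ge\cdots$ for singular values. The letter $c$ denotes absolute constants that may change between occurrences. An \emph{operation} is an arithmetic operation, comparison, square root or logarithm on real numbers, or a random draw.

\section{Gamblet Decomposition and Compression on Planar Graphs}\label{sec:gamblet}

\subsection{The abstract setting}

A symmetric positive definite matrix is called \emph{SDDM} if its off-diagonal entries are nonpositive and its row sums are nonnegative. The graph of such a matrix $A$ has an edge $uv$ of weight $w_{uv}=-A_{uv}$ whenever $u\neq v$ and $A_{uv}\ne0$. Throughout, $A$ is an $n\times n$ SDDM matrix with a planar graph, scaled so that
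\begin{equation}\label{eq:kappa}
\kappa^{-1}I\preceq A\preceq I
\end{equation}
for a given $\kappa$. We seek $\log\det A$ and the \emph{selected entries} of $\Theta:=A^{-1}$, namely those on the diagonal and on the edges, with additive error $\ve\in(0,1/2)$.

\begin{example}\label{ex:tree}
Take a connected planar graph with $n$ vertices and weights in $[1,U]$. Delete one row and the corresponding column of its Laplacian. The resulting matrix is SDDM, and its determinant is the weighted number of spanning trees. Its norm is at most $2nU$. The diagonal entries of its inverse are resistances and are at most $n$. After scaling, \eqref{eq:kappa} therefore holds with $\kappa=2n^3U$.
\end{example}

\begin{example}
The five-point discretization of $-\operatorname{div}(a\nabla\cdot)$ on a planar domain, with Dirichlet conditions, is SDDM for every positive scalar coefficient $a$. The contrast of $a$ enters $\kappa$ linearly.
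\end{example}

\begin{lemma}\label{lem:normal}
It suffices to treat matrices $A\preceq I$ of order $O(n)$ whose planar graph has all degrees in $\{1,2,3\}$ and whose row sums are at least $3\mu$, where $\mu^{-1}\le(n\kappa/\ve)^c$.
\end{lemma}

\begin{proof}
Isolated vertices are handled directly. Replace each other vertex $v$ by a path $v_1,\dots,v_{\deg v}$ with edges of weight $W$. Attach the original edges to these copies in their cyclic order, and give the row sum of $v$ to $v_1$. The new graph is planar, has degrees at most three, and has $n'\le6n$ vertices. Its matrix is $A'=A_0+WL_0$, where $L_0$ is the Laplacian of the paths with unit weights and $0\preceq A_0\preceq2I$.

Let $Q=[J\ \ N]$ have as columns the indicators of $\{v_t,\dots,v_{\deg v}\}$, with $t=1$ in $J$ and $t\ge2$ in $N$. Then $|\det Q|=1$, $\|Q\|\le n'$, $J^TA_0J=A$, $L_0J=0$ and $N^TL_0N=I$. Hence
\[
Q^TA'Q=\begin{pmatrix}A&O(n^2)\\O(n^2)&WI+O(n^2)\end{pmatrix},
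\]
where the error terms are measured in norm. For $W=(n\kappa/\ve)^c$ with $c$ large, block elimination gives
\[
\log\det A'=\log\det A+(n'-n)\log W+O(\kappa n^5/W),\qquad
A'^{-1}=JA^{-1}J^T+O(\kappa^2n^6/W).
\]
In particular $\|A'^{-1}\|=O(\kappa n^2)$. Adding $sI$ with $s=(\ve/(n\kappa))^c$ changes the log-determinant by at most $n's\|A'^{-1}\|$, and the inverse by at most $s\|A'^{-1}\|^2$. All these errors are below $\ve/8$ for suitable $c$. Finally, divide $A'+sI$ by $4W+3$.
\end{proof}

From now on $A$ has this form, $n$ is its order, and $\Lambda:=n/\mu\ge6$. We write $x\lesssim y$ for $x\le\Lambda^cy$. All tolerances will be at least a number $\eta_0$ fixed in Section \ref{sec:multi}, and $\Ot(x)$ stands for $x\log^{O(1)}(\Lambda/\eta_0)$.

Call a matrix $M$ \emph{admissible} if it is SDDM, its row sums are at least $\mu$, and $M\preceq I$. Then $M\succeq\mu I$. Principal submatrices of $M$ are admissible. So are its Schur complements
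\[
S=M[T,T]-M[T,U]M[U,U]^{-1}M[U,T],
\]
where $U$ is the complement of $T$. Indeed, $M[U,U]^{-1}$ and $-M[T,U]$ are entrywise nonnegative, and
\[
S\mathbf 1=(M\mathbf 1)_T-M[T,U]M[U,U]^{-1}(M\mathbf 1)_U\ge(M\mathbf 1)_T.
\]

\subsection{Gamblets}

\paragraph{Measurement points.}
A \emph{piece} is a set $R$ of edges, with vertex set $V(R)$. Its \emph{terminals} $\partial R$ are the vertices of $V(R)$ that also meet an edge outside $R$. We use Miller's theorem \cite{Mi}. It states that in a plane triangulation with $p$ vertices and nonnegative vertex weights, one can find in linear time a simple cycle of length $O(\sqrt p)$ whose strict interior and strict exterior each carry at most $2/3$ of the weight.

Fix a planar embedding and start from the piece containing all edges. A piece with at most $n_0$ edges, for a large constant $n_0$, is a leaf. To split a larger piece $R$, draw its components side by side with their inherited embeddings and add edges to obtain a triangulation. Weight the vertices by their degrees in $R$, and let $C_R$ be the vertex set of Miller's cycle. The child $R_1$ consists of the edges of $R$ inside or on the cycle, and $R_2:=R\setminus R_1$. Put
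\[
Z_R:=\partial R_1\cup\partial R_2\quad(Z_R:=V(R)\text{ for a leaf}),\qquad F_R:=Z_R\setminus\partial R.
\]
Then $\partial R\subset Z_R$. A vertex lies in $F_R$ exactly when $R$ is the smallest piece containing all its edges, so the sets $F_R$ partition the vertices.

\begin{lemma}\label{lem:tree}
The tree of pieces has depth $D=O(\log n)$ and is constructed in $O(n\log n)$ operations. Moreover:
\begin{enumerate}
\item $\sum_R|Z_R|^2=O(n\log^3n)$.
\item For each connected component $H$ of a piece $R$, the construction assigns the terminals of $R$ in $H$ to at most $D$ faces of $H$, each terminal lying on the boundary of its face.
\end{enumerate}
\end{lemma}

\begin{proof}
The degrees are at most three, so $|R_i|\le\frac23|R|+3|C_R|\le\frac34|R|$. This gives the depth and the cost. It also gives $\sum_Q|C_Q|^2=O(nD)$.

If $R$ is not a leaf, each vertex of $Z_R$ lies in $C_Q$ for some $Q\supseteq R$ in the tree. Thus $|Z_R|^2\le D\sum_{Q\supseteq R}|C_Q\cap V(R)|^2$. A vertex belongs to at most three pieces of a given depth. For fixed $Q$, the sum of $|C_Q\cap V(R)|^2$ over the pieces $R$ of one depth is therefore at most $3|C_Q|^2$. Summing over $Q$ and over the depths proves item 1, since the leaves contribute $O(n)$.

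For item 2 we show that a split adds at most one face. Let $H_i$ be a component of $R_i$, contained in a component $H$ of $R$. Each face of $H$ lies in a face of $H_i$, which takes care of the old terminals. New terminals lie in $C_R$. The open side of the cycle opposite to $R_i$ is connected and disjoint from $H_i$. It therefore lies in one face of $H_i$, whose boundary contains all new terminals of $H_i$. To record the assignment, we keep for each terminal one corner of its face.
\end{proof}

We list the terminals assigned to a face in the order in which their corners occur along its boundary walk.

\paragraph{Operator adapted wavelets.}
Divide the row sum of each vertex equally among its edges. This writes $A=\sum_eA_e$, where $A_e$ is positive semidefinite and supported on the endpoints of $e$. The matrix $M_R:=\sum_{e\in R}A_e$, indexed by $V(R)$, is admissible. Let $\Sigma_R$ and $S_R$ be its Schur complements onto $Z_R$ and $\partial R$, and put $B_R:=\Sigma_R[F_R,F_R]$. A vertex of $V(R)\setminus Z_R$ has all its edges in one child. Hence, abbreviating $F=F_R$ and $\partial=\partial R$ and extending matrices by zero,
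\begin{equation}\label{eq:up}
\Sigma_R=S_{R_1}+S_{R_2},\qquad
S_R=\Sigma_R[\partial,\partial]-\Sigma_R[\partial,F]\,B_R^{-1}\,\Sigma_R[F,\partial].
\end{equation}
For a leaf, $\Sigma_R=M_R$.

For $v\in F_R$, the \emph{gamblet} $\chi_v$ is the vector that equals $1$ at $v$, vanishes on $Z_R\setminus\{v\}$ and outside $V(R)$, and satisfies $A\chi_v=0$ on $V(R)\setminus Z_R$. These are the wavelets of \cite{Ow,XZO} for point measurements on nested separators, and $B_R$ is the stiffness matrix of $(\chi_v)_{v\in F_R}$. The next lemma records the classical elimination identities; \eqref{eq:down} goes back to \cite{TFC}.

\begin{lemma}\label{lem:block}
We have $\det A=\prod_R\det B_R$. For each piece $R$,
\begin{equation}\label{eq:down}
\Theta[F,\partial]=-B_R^{-1}\Sigma_R[F,\partial]\,\Theta[\partial,\partial],\qquad
\Theta[F,F]=B_R^{-1}\big(I-\Sigma_R[F,\partial]\,\Theta[F,\partial]^T\big).
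\end{equation}
\end{lemma}

\begin{proof}
The gamblets of $R$ are supported in $V(R)\setminus\partial R$. On this set $A\chi_u=0$ for every gamblet $\chi_u$ of a proper ancestor of $R$. If neither of two pieces contains the other, the supports of their gamblets are disjoint and are not joined by an edge. Thus the gamblets block-diagonalize $A$, with blocks $B_R$. The change of basis is triangular with unit diagonal, which proves the product formula.

Edges outside $R$ meet $V(R)$ only in $\partial R$. The Schur complement of $A$ onto $Z_R$ is therefore $\Sigma_R$ plus a matrix supported on $\partial\times\partial$. Its inverse is $\Theta[Z_R,Z_R]$. The rows indexed by $F$ in the product of these two matrices give \eqref{eq:down}.
\end{proof}

\subsection{Quantitative estimates}

A matrix is \emph{totally nonnegative} if all its minors are nonnegative. We use two classical facts \cite{Pi}. Such a matrix is a limit of matrices whose minors are all positive (Whitney). If it is square and is partitioned with square diagonal blocks, its determinant is at most the product of the determinants of these blocks (Gantmacher and Krein).

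\begin{lemma}\label{lem:tn}
Let $m\ge1$, and let $M=\left(\begin{smallmatrix}M_{11}&M_{12}\\M_{21}&M_{22}\end{smallmatrix}\right)$ have blocks of size $3m\times3m$ and all its minors in $[0,1]$. Then
\[
\det M_{12}\,\det M_{21}\le2^{-m^2/2}.
\]
\end{lemma}

\begin{proof}
By Whitney's theorem, followed by multiplication by a scalar close to one, we may assume that all minors lie in $(0,1]$. Put $r=3m$ and $\delta=\det M_{12}\det M_{21}$. Let $\Delta_p(i,j)$ be the minor with rows $i,\dots,i+p-1$ and columns $j,\dots,j+p-1$, and let $\Delta_0=1$. The Desnanot--Jacobi identity reads
\begin{equation}\label{eq:dj}
\Delta_p(i,j)\Delta_p(i+1,j+1)=\Delta_p(i,j+1)\Delta_p(i+1,j)+\Delta_{p+1}(i,j)\Delta_{p-1}(i+1,j+1).
\end{equation}
Dropping the last term and multiplying over a rectangle of indices gives
\begin{equation}\label{eq:monge}
\Delta_p(i,j)\Delta_p(i',j')\ge\Delta_p(i,j')\Delta_p(i',j)\qquad(i\le i',\ j\le j').
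\end{equation}

Suppose that $i+p-1\le r$ and $j+p-1\le r$. Then $\Delta_p(i,i+r)$ is a contiguous principal minor of $M_{12}$. By the Gantmacher--Krein inequality, and because all minors are at most one, it is at least $\det M_{12}$. Likewise $\Delta_p(j+r,j)\ge\det M_{21}$. Now \eqref{eq:monge} yields
\[
\Delta_p(i,j)\ge\Delta_p(i,j)\Delta_p(j+r,i+r)\ge\Delta_p(i,i+r)\Delta_p(j+r,j)\ge\delta .
\]
Thus every contiguous minor of $M_{11}$ lies in $[\delta,1]$.

For $x=(x_1,x_2,x_3,x_4)\in\{0,\dots,m\}^4$ define
\[
\varphi(x):=\log\Delta_{m+x_3-x_4}(1+x_1+x_4,\ 1+x_2+x_4).
\]
The last row and column of this minor have indices $m+x_1+x_3\le r$ and $m+x_2+x_3\le r$. Hence $\log\delta\le\varphi\le0$. Let $e_1,\dots,e_4$ be the unit vectors and $\nabla_t$ the forward difference in $x_t$. Note that $\varphi(x+e_1+e_2)=\varphi(x+e_3+e_4)$. Applying $a+b\ge2\sqrt{ab}$ to the right side of \eqref{eq:dj} and taking logarithms gives
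\[
2\varphi(x)+2\varphi(x+e_1+e_2)\ge2\log2+\sum_{t=1}^4\varphi(x+e_t)
\]
for $x\in\{0,\dots,m-1\}^4$. Equivalently,
\[
\nabla_1\nabla_2\varphi(x)+\nabla_3\nabla_4\varphi(x)\ge2\log2 .
\]
Sum over these $m^4$ points. For fixed $(x_3,x_4)$ the first term telescopes to an alternating sum of four values of $\varphi$, which is at most $2\log(1/\delta)$. The second term does the same for fixed $(x_1,x_2)$. Therefore $4m^2\log(1/\delta)\ge2m^4\log2$.
\end{proof}

Let $r=3m$ and $\theta=2^{-m^2/4}$. Call a possibly infinite totally nonnegative matrix \emph{thin} if all its $r\times r$ minors are at most $\theta$. Lemma \ref{lem:tn} says that, for any splitting of the rows and of the columns of a matrix with minors in $[0,1]$, one of the two off-diagonal blocks is thin. A thin matrix with at most $N$ rows and columns satisfies
\begin{equation}\label{eq:thin}
\sigma_r\le N2^{-m/12}.
\end{equation}
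Indeed, $\sigma_r^{2r}$ is at most the sum of the squares of the $r\times r$ minors, which is at most $N^{2r}\theta^2$.

\begin{definition}
A matrix $K$ with ordered rows and columns is an \emph{$(r_0,\eta)$-staircase} if each interval $I$ of rows can be assigned a possibly empty cyclic interval $\mathcal N(I)$ of columns so that
\begin{enumerate}
\item disjoint intervals of rows are assigned disjoint sets of columns;
\item $K[I,\mathcal N(I)^c]$ is within $\eta$, in norm, of a matrix of rank at most $r_0$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:stair}
Let $M$ be admissible, with a connected plane graph $H$ on at most $n$ vertices, and let $S$ be its Schur complement onto $T$. Let $X,Y\subset T$ be disjoint. Assume that they are listed along the boundaries of two different faces, or along two disjoint stretches of the boundary of one face. Then, for $0<\eta\le1/4$, the block $S[X,Y]$ is an $(r_0,\eta)$-staircase with $r_0=O(\log(\Lambda/\eta))$.
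\end{theorem}

\begin{proof}
Put $K=-S[X,Y]$, $k=|X|$, $k'=|Y|$ and $U=V(H)\setminus T$.

\emph{Step 1: lifting to a strip.}
The Neumann series of $M[U,U]^{-1}$ shows that $K(x,y)$ is the total weight of the walks $x=v_0,v_1,\dots,v_{l+1}=y$ with $v_1,\dots,v_l\in U$. The weight of such a walk is
\[
w_{v_0v_1}\prod_{t=1}^l\frac{w_{v_tv_{t+1}}}{M_{v_tv_t}} .
\]
We have $\sum_vw_{uv}\le M_{uu}-\mu$ and $M_{uu}\le1$. So the walks of this kind from a given $x$ to $Y$ have total weight at most one, and those with $l\ge\ell$ have total weight at most $(1-\mu)^\ell$.

Choose two disjoint closed discs that avoid $H$. Join the vertices of $X$ to the first disc and those of $Y$ to the second, in the given orders, by disjoint arcs inside the faces. If there is only one face, join $X\cup Y$ to one disc and then cut this disc in two. Removing the interiors of the discs from the sphere leaves an annulus containing $H$. Its universal cover is a strip.

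Number the lifts of $X$ by $\Z$, from left to right along one side of the strip, and the lifts of $Y$ likewise along the other side. These numberings agree cyclically with the given orders up to reversal, which does not affect the claim. We choose the numbering so that the lifts $1,\dots,k$ represent the list $X$ or its reverse. Let $\widetilde K(i,j)$ be the total weight of the lifted walks from $i$ to $j$. Then
\begin{equation}\label{eq:fold}
\widetilde K(i+k,j+k')=\widetilde K(i,j),\qquad K(i,j)=\sum_{t\in\Z}\widetilde K(i,j+tk').
\end{equation}
The row sums of $\widetilde K$ are at most one, so all its minors are at most one by Hadamard's inequality.

\emph{Step 2: $\widetilde K$ is totally nonnegative.}
We follow the argument of \cite{CIM}. Let $\widetilde M$ be the lift of $M$, with the same diagonal entries and edge weights. Take increasing lists $X'$ and $Y'$ of $p$ lifts of $X$ and of $Y$, and a finite set $U'$ of lifts of $U$. Let $K'$ be the $X'\times Y'$ matrix of the weights of the walks whose inner vertices lie in $U'$. Then $-K'$ is the Schur complement of the block $\widetilde M[U',U']$ in $\widetilde M[X'\cup U',Y'\cup U']$.

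Expand the determinant of the latter matrix. Each nonzero term consists of $p$ disjoint paths from $X'$ to $Y'$ through $U'$, and a permutation of the set $U''$ of unused vertices. A path with $l$ inner vertices contributes $(-1)^{l+1}$ through its entries and $(-1)^l$ through the sign of the permutation. Hence
\[
\det K'\,\det\widetilde M[U',U']=\sum_{\text{path systems}}\operatorname{sgn}(\pi)\Big(\prod_{\text{edges}}w_e\Big)\det\widetilde M[U'',U''],
\]
where $\pi$ is the matching of $X'$ with $Y'$ made by the paths. Together with the attached arcs, the paths are disjoint curves that cross the strip. They preserve the order, so $\pi$ is the identity. Finite principal minors of $\widetilde M$ are positive by strict diagonal dominance. Thus $\det K'\ge0$, and we let $U'$ exhaust the lifts of $U$.

\emph{Step 3: the staircase.}
Fix $m$, to be chosen below, and define
\[
j(i):=\inf\{j\in\Z:\ \widetilde K[\le i,\,>j]\text{ is thin}\}.
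\]
By periodicity and summability of the rows, the entries of $\widetilde K[\le i,>j]$ tend to zero uniformly as $j\to\infty$. So $j(i)<\infty$. Submatrices of thin matrices are thin, so $j(\cdot)$ is nondecreasing. Also $j(i+k)=j(i)+k'$. Consequently either all $j(i)$ are finite or all equal $-\infty$.

Let $I=(i,i']\subset(0,k]$. In the second case $\widetilde K[I,\Z]$ is thin, and we put $\mathcal N(I)=\emptyset$. In the first case let $\mathcal N(I)$ be the set of residues modulo $k'$ of $(j(i),j(i')]$. Since $j(k)-j(0)=k'$, disjoint intervals receive disjoint sets. The block $\widetilde K[I,>j(i')]$ is thin by definition. The block $\widetilde K[\le i,\ge j(i)]$ is not thin, so Lemma \ref{lem:tn} shows that $\widetilde K[>i,<j(i)]$ is thin.

In both cases, the columns of $\widetilde K[I,\Z]$ whose residues lie outside $\mathcal N(I)$ are covered by at most two thin blocks and one further column.

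\emph{Step 4: folding.}
The lifts of a spanning tree of $H$ divide the lifted vertices into sheets indexed by $\Z$. A simple cycle winds at most once around the annulus, so every lifted edge joins equal or adjacent sheets. Let $\mathcal C$ be the set of columns reached from the rows $1,\dots,k$ by walks with at most $\ell$ edges. Then $|\mathcal C|\le N:=n^2(2\ell+1)$.

By \eqref{eq:fold} and Step 1,
\[
K[I,Y]=\widetilde K[I,\mathcal C]\,\Phi+E,\qquad \|\Phi\|\le\sqrt N,\qquad\|E\|\le\sqrt n\,(1-\mu)^\ell,
\]
where the matrix $\Phi$ adds up the columns with equal residues. Step 3 and \eqref{eq:thin} now show that $K[I,\mathcal N(I)^c]$ is within
\[
2N^{3/2}2^{-m/12}+\sqrt n\,(1-\mu)^\ell
\]
of a matrix of rank at most $2(3m-1)+1$. This distance is at most $\eta$ for $\ell=\lceil\mu^{-1}\log(2n/\eta)\rceil$ and a suitable $m=O(\log(\Lambda/\eta))$.
\end{proof}

\subsection{Gamblet compression}

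The sets $\mathcal N(I)$ depend on the weights and are not known to us. Algorithm \ref{alg:compress} does not need them, and it tolerates inexact data. Its input is a matrix $K^\circ$ and the parameters $\eta\le1/4$ and $r_1:=\lceil r_0\log_2(1/\eta)\rceil$, where $r_0\ge1$. It is first called with all rows and all columns.

\begin{algorithm}[H]
\caption{$\texttt{Compress}(I,J)$, for an interval $I$ of rows and an ordered list $J$ of columns}\label{alg:compress}
\begin{enumerate}
\item Sweep through the columns of $K^\circ[I,J]$ and cut $J$ into consecutive \emph{runs}. Each run starts with an empty orthonormal basis. If the current column is farther than $4\eta$ from the span of the basis, append its normalized residual. Record the coordinates of the column's projection onto the basis. Close the run when its basis has $r_1$ vectors.
\item Store the bases and coordinates of the four longest runs, or of all runs if there are fewer. Let $J'$ list the columns in the other runs.
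\item If $J'\ne\emptyset$, halve $I$ into $I_1,I_2$ and call $\texttt{Compress}(I_1,J')$ and $\texttt{Compress}(I_2,J')$.
\end{enumerate}
\end{algorithm}

\begin{lemma}\label{lem:compress}
Let $K$ be a $k\times k'$ matrix that is an $(r_0,\eta)$-staircase, with $\|K\|\le1$ and $\|K^\circ-K\|\le\eta$. Algorithm \ref{alg:compress} takes $O(kk'r_1\log(2k))$ operations. It represents a matrix $\widehat K$ whose entries are within $5\eta$ of those of $K$. Both $\widehat K$ and $\widehat K^T$ can be applied in $O((k+k')r_1\log(2k))$ operations.
\end{lemma}

\begin{proof}
If $|I|<r_1$ there is only one run, so the recursion terminates. Each entry of $K^\circ$ belongs to exactly one stored run, where it is reproduced to within $4\eta$. This gives the error bound.

A closed run cannot be contained in $\mathcal N(I)^c$. Indeed, the $r_1$ columns that produced its basis span a volume larger than $(4\eta)^{r_1}$. On the other hand, $K^\circ[I,\mathcal N(I)^c]$ has $\sigma_1\le2$ and $\sigma_{r_0+1}\le2\eta$. Any $r_1$ of its columns thus span a volume of at most
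\[
2^{r_0}(2\eta)^{r_1-r_0}=\eta^{-r_0}(2\eta)^{r_1}\le(4\eta)^{r_1}.
\]

The set $J\setminus\mathcal N(I)$ consists of at most two intervals of the list $J$. Neither contains a closed run, so each meets at most two runs. Thus four runs cover $J\setminus\mathcal N(I)$, and removing the four longest leaves $|J'|\le|\mathcal N(I)|$ columns. The sets $\mathcal N(I)$ on one level of the recursion are disjoint. The lists $J$ on any level therefore have total length at most $2k'$. A call costs $O(|I||J|r_1)$ operations and stores $O((|I|+|J|)r_1)$ numbers. Summing over the $O(\log(2k))$ levels proves the lemma.
\end{proof}

\begin{proposition}\label{prop:fast}
Let $R$ be a piece, $k=|\partial R|$ and $\eta_0\le\eta\le1/4$. From a symmetric matrix $S^\circ$ with $\|S^\circ-S_R\|\le\eta$, one can build in $\Ot(k^2)$ operations a matrix $\widehat S$ that satisfies $\|\widehat S-S_R\|\le5k\eta$ and can be applied in $\Ot(k)$ operations.
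\end{proposition}

\begin{proof}
Entries of $S_R$ between different components of $R$ vanish, and we store the diagonal directly. Within a component, group the terminals by faces as in Lemma \ref{lem:tree}. Each pair of distinct faces gives one block. Halving the list of a single face repeatedly gives one block for each pair of sibling intervals. These blocks and their transposes partition the remaining entries, and each terminal occurs in $O(\log n)$ of them. Apply Theorem \ref{thm:stair} and Lemma \ref{lem:compress} to each block.
\end{proof}

\begin{remark}
Step 3 of the proof of Theorem \ref{thm:stair} also applies to any finite totally nonnegative matrix of norm at most one. One takes $j(i)$ to be the least nonnegative $j$ for which the block is thin, and no folding is needed. Hence every such $k\times k$ matrix can be applied to accuracy $\eta$ in $k\log^{O(1)}(k/\eta)$ operations, after a preprocessing of $k^2\log^{O(1)}(k/\eta)$ operations.
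\end{remark}

\section{Gamblet Correction Method for Determinants and Inverses}\label{sec:method}

The compressed matrices are accurate and fast to apply, but they give no direct way to solve linear systems. For this we use two results of Spielman and Teng. Let $M$ be a $k\times k$ SDDM matrix with $z$ nonzero entries, and let $p\in(0,1/2)$.
\begin{itemize}
\item[(A)] One can compute an SDDM matrix $P$ with $k\log^{O(1)}(k/p)$ nonzero entries and $0.9M\preceq P\preceq1.1M$. This is spectral sparsification \cite{ST11,SS}, applied to the Laplacian part of $M$.
\item[(B)] Given $b$, one can compute $y$ with $\|y-M^{-1}b\|_M\le0.1\|M^{-1}b\|_M$, where $\|x\|_M^2=x^TMx$ \cite{ST14}.
\end{itemize}
Each routine succeeds with probability at least $1-p$. Its cost is $z$ times a polynomial in the logarithms of $k/p$ and of the ratio between the largest and the smallest weight. We take $p=\eta_0^2$, and all calls below cost $\Ot(z)$.

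\subsection{One Correction Step}

Let $R$ be a piece with children $R_1,R_2$. Suppose that we know symmetric matrices $S_i^\circ$ with $\|S_i^\circ-S_{R_i}\|\le\eta$. We prepare two approximations of $\Sigma_R$.

The accurate one is $\widehat\Sigma:=\widehat S_1+\widehat S_2$, obtained from Proposition \ref{prop:fast}. For the crude one, form $\Sigma^\circ$ from $S_1^\circ+S_2^\circ$ by setting to zero every off-diagonal entry larger than $-\eta$. Then let $P$ be the result of (A) applied to $\Sigma^\circ$. For $F\subset Z_R$, Algorithm \ref{alg:step} improves an approximate solution $x$ of $\Sigma_R[F,F]x=b$.

\begin{algorithm}[H]
\caption{One Correction Step}\label{alg:step}
\begin{enumerate}
\item Compute the residual $\rho=b-\widehat\Sigma[F,F]x$.
\item Use (B) to find an approximate solution $y$ of $P[F,F]y=\rho$. Return $x+y$.
\end{enumerate}
\end{algorithm}

Let $\texttt{Solve}_R(F,b)$ be the result of $\lceil\log_2(1/\eta)\rceil$ such steps, starting from $x=0$.

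\begin{theorem}\label{thm:step}
Let $k=|Z_R|$ and $\eta_0\le\eta\le\Lambda^{-c}$, with $c$ sufficiently large. The preparation costs $\Ot(k^2)$ operations, and each call of $\texttt{\upshape Solve}_R$ costs $\Ot(k)$. If the randomized routines succeed, then
\[
\|\widehat\Sigma-\Sigma_R\|\lesssim\eta,\qquad
\big\|\texttt{\upshape Solve}_R(F,b)-\Sigma_R[F,F]^{-1}b\big\|\lesssim\eta\|b\|.
\]
\end{theorem}

\begin{proof}
The first estimate follows from \eqref{eq:up} and Proposition \ref{prop:fast}. The entries of $\Sigma^\circ$ are within $3\eta$ of those of the admissible matrix $\Sigma_R$, and $3k\eta\le\mu/100$. Hence $\Sigma^\circ$ is SDDM and $0.99\Sigma_R\preceq\Sigma^\circ\preceq1.01\Sigma_R$. The matrix $P$ has $\Ot(k)$ nonzero entries, and its principal submatrices are SDDM. The cost bounds follow.

For the rest of the proof, let $\Sigma$, $\widehat\Sigma$ and $P$ denote the principal submatrices on $F$. The eigenvalues of $P^{-1}\Sigma$ lie in $[3/4,5/4]$. Put $e=x-\Sigma^{-1}b$ and $\zeta=P^{-1}(\Sigma-\widehat\Sigma)x$. Then $P^{-1}\rho=-P^{-1}\Sigma e+\zeta$, and the error after one step is
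\[
e^+=(I-P^{-1}\Sigma)e+\zeta+(y-P^{-1}\rho).
\]
By (B),
\[
\|e^+\|_P\le\tfrac14\|e\|_P+\|\zeta\|_P+\tfrac1{10}\big(\tfrac54\|e\|_P+\|\zeta\|_P\big)
=\tfrac38\|e\|_P+\tfrac{11}{10}\|\zeta\|_P .
\]
The spectra of $P$ and $\Sigma$ lie in $[\mu/2,2]$, so $\|\zeta\|_P\lesssim\eta\|x\|\lesssim\eta(\|e\|_P+\|b\|)$. For $\eta$ as assumed, there is therefore an absolute constant $c'$ with
\[
\|e^+\|_P\le\tfrac12\|e\|_P+\Lambda^{c'}\eta\|b\|.
\]
The initial error is $\lesssim\|b\|$. Iterating this inequality proves the second estimate.
\end{proof}

\subsection{Multilevel Method for Determinants and Inverses}\label{sec:multi}

We never factorize a large block $B_R$. Instead, order $F_R$ arbitrarily, let $F^t$ be its first $t$ elements, and let $e_t$ be the last unit vector of $\R^{F^t}$. Cramer's rule gives
\begin{equation}\label{eq:cramer}
\log\det B_R=-\sum_{t=1}^{|F_R|}\log\big(e_t^T\,\Sigma_R[F^t,F^t]^{-1}e_t\big).
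\end{equation}
Each argument of the logarithm lies in $[1,\mu^{-1}]$ and is obtained from one linear solve. For a large absolute constant $c_0$, set
\[
\eta_0:=\ve\Lambda^{-c_0(2D+4)},\qquad\eta_t:=\Lambda^{c_0t}\eta_0 .
\]

\begin{algorithm}[H]
\caption{Multilevel Correction Scheme}\label{alg:full}
At a leaf, all formulas below are evaluated exactly. At any other piece, products with $\Sigma_R$ use $\widehat\Sigma$ and linear systems use $\texttt{Solve}_R$.
\begin{enumerate}
\item Visit the pieces from fine to coarse. For a piece $R$ at depth $t$:
\begin{itemize}
\item If $R$ is not a leaf, prepare $\widehat\Sigma$ and $P$ with tolerance $\eta_{D-t-1}$, and keep them.
\item Evaluate $S_R$ column by column from \eqref{eq:up}. Let $S_R^\circ$ be the symmetric part of the result.
\item Evaluate $\log\det B_R$ from \eqref{eq:cramer}.
\end{itemize}
\item Visit the pieces from coarse to fine. For a piece $R$, take $\Theta[\partial R,\partial R]$ from its parent; this block is empty at the root. Evaluate the rest of $\Theta[Z_R,Z_R]$ column by column from \eqref{eq:down}.
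\item Return the sum of the computed values of $\log\det B_R$, and the entries of $\Theta$ computed at the leaves.
\end{enumerate}
\end{algorithm}

\begin{theorem}\label{thm:main}
Let $A$ be an $n\times n$ SDDM matrix with a planar graph and $\kappa^{-1}I\preceq A\preceq I$, and let $\ve\in(0,1/2)$. With probability at least $1-\ve$, the reduction of Lemma \ref{lem:normal} followed by Algorithm \ref{alg:full} computes $\log\det A$, and all entries of $A^{-1}$ on the diagonal and on the edges, with additive error at most $\ve$. The number of operations is
\[
n\log^{O(1)}(n\kappa/\ve).
\]
\end{theorem}

\begin{proof}
By Lemma \ref{lem:normal}, with a constant factor absorbed into $\ve$, we may assume that $A$ is normalized. Suppose first that all randomized calls succeed.

Every matrix in \eqref{eq:up}, \eqref{eq:down} and \eqref{eq:cramer} has order at most $n$ and norm at most $\mu^{-1}$. Each column, or each term of the sum, is evaluated with a bounded number of products and solves. By Theorem \ref{thm:step}, if the tolerance at a piece and the errors of its inputs are at most $\eta\le\Lambda^{-c}$, then the errors of its outputs are $\lesssim\eta$. Choose $c_0$ larger than the exponents in these two conditions. They are absolute constants, because they refer to a single piece. All $\eta_t$ with $t\le2D+3$ are then at most $\Lambda^{-c_0}$.

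Induction from the leaves shows that, at depth $t$, the errors of $S_R^\circ$ and of $\log\det B_R$ are at most $\eta_{D-t}$. In particular, the tolerances used in step 1 are valid. There are $O(n)$ pieces, so by Lemma \ref{lem:block} the error of $\log\det A$ is $O(n\eta_D)$, which is at most $\ve$.

Induction from the root shows that, at depth $t$, the error of $\Theta[Z_R,Z_R]$ is at most $\eta_{D+t+1}\le\ve$. Every edge belongs to a leaf, and $Z_R=V(R)$ for a leaf. So all selected entries are obtained.

A piece requires one preparation and $O(|Z_R|)$ products and solves. By Theorem \ref{thm:step} this costs $\Ot(|Z_R|^2)$, and Lemma \ref{lem:tree} bounds the total by $\Ot(n)$. Since
\[
\log(\Lambda/\eta_0)=O\big(\log n\cdot\log(n\kappa/\ve)\big),
\]
this is the stated bound. Finally, there are $O(n\log^3n\,\log(1/\eta_0))$ randomized calls. Each fails with probability at most $\eta_0^2$, so the total failure probability is at most $\ve$ when $c_0$ is large.
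\end{proof}

\begin{corollary}
For a connected planar graph with $n$ vertices and weights in $[1,U]$, the weighted number of spanning trees and the effective resistances of all edges can be computed to relative error $\ve$, with probability at least $1-\ve$, in $n\log^{O(1)}(nU/\ve)$ operations.
\end{corollary}

\begin{proof}
Use the matrix of Example \ref{ex:tree}, and extend its inverse $\Theta$ by zero at the deleted vertex. An additive error in the log-determinant gives a relative error in the count, which we return through its logarithm. The resistance of an edge $uv$ is $\Theta_{uu}+\Theta_{vv}-2\Theta_{uv}$, and it is at least $1/(nU)$. It therefore suffices to apply Theorem \ref{thm:main} to the scaled matrix with accuracy $\ve/(nU)^c$.
\end{proof}

\begin{remark}
The dependence on $n$ is optimal up to logarithmic factors, since the input must be read. We count operations on real numbers, as in the bounds for nested dissection, and have not analyzed rounding errors. We have not optimized the power of the logarithm and report no numerical experiments. The sign condition on $A$ is used both for total nonnegativity and in (A) and (B). The theorem therefore makes no claim about general planar matrices, such as the Kasteleyn matrices that count perfect matchings.
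\end{remark}

\end{document}
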